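\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hil}{\mathcal H}
\newcommand{\Pc}{\mathcal P}
\newcommand{\T}{\mathcal T}
\newcommand{\Z}{\mathcal Z}
\newcommand{\I}{\mathcal I}
\newcommand{\h}{\mathfrak h}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\mb}{\mathbf}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\rg}{rg}
\DeclareMathOperator{\ad}{ad}

\title{Blowup stability of Yang--Mills fields without symmetry in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

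\begin{abstract}
The Yang--Mills equations on $(1+d)$-dimensional Minkowski space with gauge group $SO(d)$ have an explicit self-similar blowup solution. For all sufficiently large $d$ we show that it is asymptotically stable, modulo Poincar\'e and gauge transformations, under arbitrary small perturbations that satisfy the Gauss law. No symmetry is assumed, and the proof is not computer-assisted.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\noindent In five or more space dimensions the Yang--Mills equations are energy-supercritical, and smooth solutions can break down in finite time. Simulations of equivariant fields point to one explicit self-similar solution as the generic blowup profile \cite{BT,BB}, and its stability within the equivariant class is by now well understood. Equivariance, however, turns a gauge theory into a single radial wave equation. Whether the blowup survives general perturbations has remained open. In this paper we prove that it does when the dimension is large. We know of no earlier proof of stable blowup for the hyperbolic Yang--Mills equations, in any dimension, that does not restrict the perturbations to a symmetry class.

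A connection on $\R^{1,d}$ is an $\so(d)$-valued one-form $A$. Its curvature is $F[A]_{\mu\nu}=\pd_\mu A_\nu-\pd_\nu A_\mu+[A_\mu,A_\nu]$, and the Yang--Mills equations read
\begin{equation}\label{YM}
\pd^\mu F[A]_{\mu\nu}+[A^\mu,F[A]_{\mu\nu}]=0 .
\end{equation}
Initial data are pairs $(\bar A_j,\bar E_j)$, prescribing $A_j$ and $F[A]_{0j}$, that satisfy the Gauss law $\pd^j\bar E_j+[\bar A^j,\bar E_j]=0$. Write $x\wedge y=xy^\top-yx^\top$. For $d\ge5$, Eq.~\eqref{YM} has the solution
\begin{equation}\label{Astar}
A_{*0}=0,\qquad A_{*j}(t,x)=\phi(t,|x|)\,x\wedge e_j,\qquad \phi(t,r)=\frac{\alpha_d}{\beta_dt^2+r^2},
\end{equation}
where
\[
\alpha_d=2+2\sqrt{\frac{d-4}{3(d-2)}},\qquad \beta_d=\frac{2d-8+\sqrt{3(d-2)(d-4)}}3 .
\]
It is due to Bizo\'n \cite{B} for $d=5$ and to Bizo\'n and Biernat \cite{BB} in general. Its curvature blows up at the vertex of the cone
\[
\mathcal C=\{(t,x):t<0,\ |x|\le|t|\}.
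\]
We pose data at $t=-2$ and write $A^g=g^{-1}Ag+g^{-1}dg$ for the action of a gauge transformation.

\begin{thm}\label{main}
There is $d_0$ with the following property. For each $d\ge d_0$ and each sufficiently large integer $k$ there are $\delta_*,\eps_*,C>0$ such that the following holds. Let $(\bar A,\bar E)$ be smooth initial data on $\overline{\B^d_3}$ with
\[
\delta:=\|\bar A-A_*(-2,\cdot)\|_{H^k(\B_3^d)}+\|\bar E-\pd_tA_*(-2,\cdot)\|_{H^{k-1}(\B_3^d)}\le\delta_* .
\]
Then there is a Poincar\'e transformation $\Lambda$, within distance $C\delta$ of the identity, such that Eq.~\eqref{YM} has a unique smooth solution $A$ on $\Lambda(\mathcal C)\cap\{t\ge-2\}$ with $A_0=0$ and these data. Moreover, there is a smooth $g:\mathcal C\cap\{t\ge-1\}\to SO(d)$ such that $a=(\Lambda^*A)^g-A_*$ satisfies
\begin{equation}\label{decay}
|t|\,\|a(t,|t|\,\cdot)\|_{H^k(\B^d)}+t^2\|(\pd_ta)(t,|t|\,\cdot)\|_{H^{k-1}(\B^d)}\le C\delta\,|t|^{\eps_*},\qquad -1\le t<0 .
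\end{equation}
\end{thm}

We add a few comments.
\begin{itemize}
\item With $A_*$ in place of $a$, the left side of \eqref{decay} is a positive constant. By Sobolev embedding, the curvature of $(\Lambda^*A)^g$ is $F[A_*]+O(\delta|t|^{\eps_*-2})$. Hence the gauge invariant quantity $|F[A]|$ blows up at $\Lambda(0)$ at the self-similar rate.
\item Every small smooth perturbation $(\bar A,\bar E)$ can be made to satisfy the Gauss law by adding to $\bar E$ a small covariant gradient, found from a Dirichlet problem. Cutting off $\phi$ and $\pd_t\phi$ at large $r$ preserves the Gauss law, so the theorem also yields an open set of smooth finite-energy data on $\R^d$ that blow up.
\item The number $d_0$ comes from a limiting argument and is not computed. Nothing is claimed for $5\le d<d_0$.
\item The stability is narrow. The linearized equation has a quadrupole mode that decays only at the rate $c_*/d+o(1/d)$, with an explicit $c_*\approx4.1$; see Proposition \ref{quad}.
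\end{itemize}

\subsection{Related results}
For $d=3$ solutions are globally regular \cite{EM}. In the critical dimension $d=4$ we mention the threshold theorem \cite{OT} and the stable equivariant blowup of \cite{RR}. Supercritical self-similar solutions were first constructed in \cite{CST}. The equivariant stability of $A_*$ was proved for $d=5$ by Donninger \cite{D} and Costin, Donninger, Glogi\'c and Huang \cite{CDGH}, and for higher odd $d$ by Glogi\'c \cite{G}. Donninger and Ostermann \cite{DO1,DO2} treated all $d\ge5$ and regions beyond the cone. Further equivariant profiles and their spectra are studied in \cite{BGW,B26}. For the parabolic flow in five dimensions, see the recent work on mode stability \cite{GW}.

The closest precedent is the theorem of Donninger and Moscatelli \cite{DM} on blowup stability of wave maps without symmetry, which rests on the mode stability results \cite{WKD,DM2}. We take over its main idea, which has roots in \cite{MRRS,GLM}. In similarity coordinates each derivative adds one unit of damping, whereas the top-order cost of a first order perturbation does not depend on the number of derivatives. At high regularity the linearized flow is therefore a compact perturbation of a decaying one. The nonlinear argument in Section \ref{nonlin} follows the scheme of \cite{DM} as well.

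For wave maps the mode equations decouple into scalar ones. We know of no such decoupling here, and use $1/d$ as a small parameter instead, a device familiar from general relativity \cite{EST}. In the limit equations we remove symmetry modes by a Darboux transformation and then study a recurrence, as in \cite{CDGH,CDG}. Variations obtained by contracting the curvature with a vector field, which we use in Section \ref{secquad}, go back to \cite{BL}.

\subsection{Symmetries}\label{sym}
From now on $F=F[A_*]$ and $D_\mu=\pd_\mu+[A_{*\mu},\cdot\,]$. With $'=r^{-1}\pd_r$, $P=\phi(2-r^2\phi)$ and $R=\phi'+\phi^2$, we have
\begin{equation}\label{F}
F_{0k}=\phi_t\,x\wedge e_k,\qquad F_{jk}=P\,e_j\wedge e_k+R\,x\wedge(x_je_k-x_ke_j).
\end{equation}
Let $\mathfrak k$ be the span of the translations $\pd_\mu$ and the boosts $t\pd_j+x_j\pd_t$. The linearization of Eq.~\eqref{YM} at $A_*$ has the solutions
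\begin{equation}\label{trivial}
\mathcal L_KA_*+D\chi,\qquad K\in\mathfrak k,\quad\chi\in C^\infty(\mathcal C,\so(d)),
\end{equation}
which we call \emph{trivial}. The same word is used after complexification. An example is $(\iota_KF)_\nu=K^\mu F_{\mu\nu}$, since $\iota_KF=\mathcal L_KA_*-D(\iota_KA_*)$. We shall need that
\begin{equation}\label{indep}
\iota_KF+D\chi=0\quad\text{implies}\quad K=0\text{ and }\chi=0 .
\end{equation}
Indeed, such a $K$ annihilates the gauge invariant function $\operatorname{tr}(F_{\mu\nu}F^{\mu\nu})$. This function is nonzero, rational, radial, homogeneous of degree $-4$, and smooth on $\R^{1,d}\setminus\{0\}$. By homogeneity and parity, the time translation, space translation and boost parts of $K$ annihilate it separately. If one of them were nonzero, the function would be a multiple of $r^{-4}$, $t^{-4}$ or $(t^2-r^2)^{-2}$, and none of these is smooth away from the origin. So $K=0$ and $D\chi=0$. Then $\chi(t,0)$ commutes with all $F_{jk}(t,0)$, which span $\so(d)$. Hence $\chi$ vanishes on the axis, and being parallel it vanishes everywhere.

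The group $SO(d)$ acts on $\so(d)$-valued forms by a rotation of space combined with conjugation, and this action fixes $A_*$. We label its irreducible representations $V_\pi$ by Young diagrams $\pi$, with $|\pi|$ boxes. A function in the corresponding isotypic component is said to have \emph{type} $\pi$.

\subsection{Gauge fixing}\label{gauge}
For $A=A_*+a$ put $G=D^\mu a_\mu$ and consider
\begin{equation}\label{red}
\pd^\mu F[A]_{\mu\nu}+[A^\mu,F[A]_{\mu\nu}]+\pd_\nu G+[A_\nu,G]=0 .
\end{equation}
This is a semilinear wave system for $a$. Its nonlinear terms have the form $a\,\pd a$, $A_*aa$ and $aaa$, and its linear part is
\[
(\Pc a)_\nu=D^\mu D_\mu a_\nu+2[a^\mu,F_{\mu\nu}] .
\]
Thus $\Pc a$ is the linearization of \eqref{YM} plus $DG$. The covariant divergence of \eqref{red} is a homogeneous wave equation for $G$. If $G=0$ and the Gauss law hold initially, then the component $\nu=0$ of \eqref{red} gives $\pd_tG=0$ initially. In that case $G\equiv0$, and $A$ solves Eq.~\eqref{YM}.

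\subsection{Similarity coordinates}
On $\mathcal C$ we use $\tau=-\log|t|$ and $\xi=x/|t|$. A \emph{mode of rate} $\lambda\in\C$ is a solution of $\Pc a=0$ of the form
\[
a=|t|^{-\lambda-1}\sum_{j=0}^m\tau^jf_j(\xi),\qquad f_j\in C^\infty(\overline{\B^d},\mathbb F),\quad \mathbb F=\C^{1+d}\otimes\so(d).
\]
The powers of $\tau$ allow for Jordan blocks. A \emph{scalar mode} of rate $\lambda$ is a solution $\chi=|t|^{-\lambda}\sum_j\tau^jf_j(\xi)$ of $D^\mu D_\mu\chi=0$ with values in $\C\otimes\so(d)$. In that case $D\chi$ is a mode of the same rate. Most of our work goes into the following statement.

\begin{thm}[Mode stability]\label{modes}
For all sufficiently large $d$, every mode whose rate satisfies $\Real\lambda\ge0$ is trivial.
\end{thm}

\subsection{Notation}
The metric has signature $(-,+,\dots,+)$. Greek indices run from $0$ to $d$, lowercase Latin indices from $1$ to $d$, and repeated indices are summed. The ball of radius $\rho$ about the origin is $\B^d_\rho$, and $\B^d=\B_1^d$. The matrices $e_j\wedge e_k$, $j<k$, are orthonormal, $\mathbb F$ carries the resulting positive definite norm, and $\Sp^{d-1}$ has measure one. We set $N=\xi^j\pd_{\xi^j}$. In Sections \ref{secred}--\ref{secspec} constants are independent of $d$. Elsewhere they may depend on $d$ and $k$.

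\subsection{Outline of the proof}
\begin{itemize}
\item For large $k$ the linear flow decays outside a finite-dimensional space of modes.
\item Modes of a fixed type extend analytically to $|\xi|<\sqrt{\beta_d}\simeq\sqrt d$. An estimate for Taylor series on this scale confines the unstable modes to a bounded set of rates and a finite set of types, both independent of $d$.
\item For each type, the mode equations converge as $d\to\infty$ to a direct sum of copies of four explicit equations. These are analyzed in Appendix \ref{app}. Rouch\'e's theorem then bounds the number of unstable modes.
\item Trivial modes attain this bound for all types but one. In the limit, linear volume-preserving deformations of space cost nothing, and this produces an additional neutral mode. We compute the first correction to its rate and find that it is negative.
\item Finally, Brouwer's theorem selects a Poincar\'e transformation and a gauge that place the given solution on the stable manifold of $A_*$ for Eq.~\eqref{red}.
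\end{itemize}

\section{Linear stability}
\subsection{First order formulation}
Write $\Pc=-\pd_t^2+\Delta+V$. The operator $V$ is of first order and contains no time derivatives. When it acts on functions of $\xi$, it is evaluated at $t=-1$. For $\mb u=(|t|a,t^2\pd_ta)$, Eq.~\eqref{red} becomes
\begin{equation}\label{evol}
\pd_\tau\mb u=\mb L\mb u+\mb N(\mb u),\qquad \mb L=\mb L_0-\mb I+\mb L',
\end{equation}
where $\mb N$ collects the nonlinear terms and
\[
\mb L_0\mb f=(f_2-Nf_1,\ \Delta f_1-Nf_2-f_2),\qquad \mb L'\mb f=(0,Vf_1).
\]
Let $\Hil^k=H^k\times H^{k-1}(\B^d,\mathbb F)$. Following \cite{DM}, we use the equivalent inner products
\begin{gather*}
(\mb f|\mb g)_{\Hil^1}=(\nabla f_1|\nabla g_1)_{L^2(\B^d)}+(f_2|g_2)_{L^2(\B^d)}+\int_{\pd\B^d}f_1\cdot\overline{g_1}\,dS,\\
(\mb f|\mb g)_{\dot\Hil^k}=\sum_{i_1,\dots,i_{k-1}}(\pd_{i_1}\cdots\pd_{i_{k-1}}\mb f\,|\,\pd_{i_1}\cdots\pd_{i_{k-1}}\mb g)_{\Hil^1},\qquad
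(\mb f|\mb g)_{\Hil^k}=(\mb f|\mb g)_{\dot\Hil^k}+(\mb f|\mb g)_{\Hil^1},
\end{gather*}
where $k\geq2$ and $dS$ is the unnormalized surface measure. By \cite[Lemma 2.1 and Proposition 2.1]{DM}, the closure of $\mb L_0$, initially defined on smooth functions, generates a strongly continuous semigroup on $\Hil^k$, and
\begin{equation}\label{free}
\Real(\mb L_0\mb f|\mb f)_{\dot\Hil^k}\le(\tfrac d2-k)\|\mb f\|^2_{\dot\Hil^k}
\end{equation}
for smooth $\mb f$. Since $\mb L'$ is bounded, $\mb L$ generates a semigroup $\mb S(\tau)$.

\subsection{Properties of the generator}
\begin{prop}\label{split}
Let $d\ge5$ and let $k$ be sufficiently large. There are $\eps_*>0$ and a finite-rank projection $\mb P$ on $\Hil^k$, commuting with $\mb S(\tau)$ and with complex conjugation, such that
\[
\|\mb S(\tau)(\mb I-\mb P)\|\lesssim e^{-\eps_*\tau},\qquad\tau\ge0 .
\]
The range of $\mb P$ is spanned by the data at $t=-1$ of the modes with $\Real\lambda\ge0$.
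\end{prop}
\begin{proof}
If $\pd^I$ is a derivative of order $k-1$, the Leibniz rule gives
\[
\|\pd^IVf_1\|_{L^2}\le C\|\nabla\pd^If_1\|_{L^2}+C_k\|f_1\|_{H^{k-1}},
\]
where $C$ does not depend on $k$. Also $|(\mb L\mb f|\mb f)_{\Hil^1}|\lesssim\|\mb f\|_{\Hil^2}^2$. Together with \eqref{free}, this shows for large $k$ that
\[
\Real(\mb L\mb f|\mb f)_{\Hil^k}\le-\|\mb f\|^2_{\Hil^k}+C_k'\|\mb f\|^2_{\Hil^{k-1}} .
\]
The embedding $\Hil^k\subset\Hil^{k-1}$ is compact, so the last term equals $(\mb K\mb f|\mb f)_{\Hil^k}$ with $\mb K$ compact. The semigroup generated by $\mb L-\mb K$ therefore has norm at most $e^{-\tau}$. By Duhamel's formula it differs from $\mb S(\tau)$ by a compact operator, that is, $\mb S$ is quasi-compact. For such semigroups the spectrum of the generator in $\Real\lambda\ge0$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the kernel of the associated Riesz projection $\mb P=\mb P_k$; see \cite[Section V.3]{EN}.

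For $k'>k$ we have $\rg\mb P_{k'}\subset\rg\mb P_k$, and $\ker\mb P_{k'}\subset\ker\mb P_k$ because these kernels consist of the data with decaying orbits. Hence $\mb P_k\Hil^{k'}=\rg\mb P_{k'}$. This space is dense in the finite-dimensional space $\rg\mb P_k$, so the two coincide. The generalized eigenvectors are thus smooth, and their orbits are exactly the modes.
\end{proof}

\subsection{Reduction to finitely many types}\label{secred}
Write $x=r\omega$ and let $e_A$, $A=1,\dots,d-1$, be an orthonormal basis of $T=\omega^\perp$. Then $\so(d)=\Lambda^2T\oplus(\omega\wedge T)$, and we denote by $\Pi$ the projection onto the second summand. The skew-symmetric maps $J_A=\ad(e_A\wedge\omega)$ exchange the two summands, and
\begin{equation}\label{J}
J_A(\omega\wedge Y)=e_A\wedge Y\quad(Y\in T),\qquad -J_AJ_A=(d-2)\Pi+2(1-\Pi).
\end{equation}
Split $a$ into $a_0$, $a_r=\omega^ja_j$ and $a_A=e_A^ja_j$. Let $\pd_A$ differentiate Cartesian components along the unit sphere. By \eqref{Astar} and \eqref{F},
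\begin{equation}\label{V}
V=-2\phi J_A\pd_A+r^2\phi^2J_AJ_A+\mathcal F,
\end{equation}
where
\begin{equation}\label{calF}
\begin{aligned}
(\mathcal Fa)_0&=-2r\phi_tJ_Aa_A,\qquad\qquad(\mathcal Fa)_r=-2(P+r^2R)J_Aa_A,\\
(\mathcal Fa)_B&=-2r\phi_tJ_Ba_0+2(P+r^2R)J_Ba_r+2P[a_A,e_A\wedge e_B].
\end{aligned}
\end{equation}
The modes of rate $\lambda$ correspond to the solutions $f=\sum\tau^jf_j$ of $\T_d(\lambda+\pd_\tau)f=0$, where
\[
\T_d(\lambda)=(N+\lambda+1)(N+\lambda+2)-\Delta-V .
\]
For scalar modes one replaces $\lambda$ by $\lambda-1$ and omits $\mathcal F$. We call the resulting pencil $\T_d^{\rm sc}$.

Since $\mathbb F$ consists of tensors of rank at most three, a function of type $\pi$ involves only spherical harmonics of degrees $\ell$ with $|\ell-|\pi||\le3$. If it is smooth, it is therefore a finite sum $\sum_ih_i(\xi)u_i(|\xi|^2)$. Here $u_i\in C^\infty([0,1])$, and the $h_i$ form a homogeneous basis of the $\mathbb F$-valued harmonic polynomials of type $\pi$.

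\begin{lem}\label{analytic}
For a mode or scalar mode of type $\pi$, the coefficients $u_i(s)$ of all $f_j$ extend holomorphically to $|s|<\beta_d$.
\end{lem}
\begin{proof}
The operator $V$ differentiates only tangentially, and its coefficients are polynomials divided by powers of $\beta_d+|\xi|^2$. So the vector $u$ of all coefficients satisfies
\[
s(1-s)\pd_s^2u+M_1(s)\pd_su+M_2(s)u=0,
\]
with matrices $M_1,M_2$ that are holomorphic in $|s|<\beta_d$. The first order system for $(u,\pd_su)$ has simple poles at $0$ and $1$. At such a point every formal power series solution converges \cite[Chapter 4]{CL}, and by Gronwall's inequality a solution that vanishes to infinite order is zero. Hence $u$ is holomorphic near $[0,1]$. Its monodromy around both singular points is trivial, so it extends to the whole disc.
\end{proof}

Let $\h$ be the Hilbert space of series $f=\sum_nf^{(n)}$ of homogeneous polynomials of degree $n$, with
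\[
\|f\|_\h^2=\sum_n(\beta_d/4)^n\|f^{(n)}\|^2_{L^2(\Sp^{d-1})}.
\]
In terms of $\zeta=r/\sqrt{\beta_d}$, this is the mean of $\|f(r\,\cdot)\|_{L^2(\Sp^{d-1})}^2$ over the complex circle $|\zeta|=\frac12$. The part of $\h$ of type $\pi$ has the form $V_\pi\otimes\h_\pi$. We regard the pencils as operators on $\h_\pi$ whose domain is that of $N^2$.

Recall that the algebraic multiplicity of $\lambda$ for a Fredholm pencil $\T$ is the dimension of the space of solutions of $\T(\lambda+\pd_\tau)f=0$ that are polynomial in $\tau$. For $\beta_d>4$, Lemma \ref{analytic} shows that the modes of type $\pi$ and rate $\lambda$ form a space whose dimension is $\dim V_\pi$ times this multiplicity.

\begin{lem}\label{apriori}
There is a constant $C_0$ such that, for all large $d$, the operator $\T_d(\lambda)$ is invertible on $\h_\pi$ whenever $\Real\lambda\ge-\frac12$ and $|\lambda|+|\pi|\ge C_0$. The same holds for $\T_d^{\rm sc}$.
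\end{lem}
\begin{proof}
If $h$ is a harmonic polynomial of degree $\ell\le n$, then
\begin{equation}\label{lap}
\Delta(r^{n-\ell}h)=(n-\ell)(n+\ell+d-2)\,r^{n-\ell-2}h .
\end{equation}
Since $\beta_d\simeq d$, this gives $\|\Delta f\|_\h\lesssim\|(N^2/d+N)f\|_\h$. For $t=-1$ and $|\zeta|=\frac12$ we have
\begin{equation}\label{sizes}
|r|\simeq d^{1/2},\qquad|\phi|+|\phi_t|+|P|+|r^2R|\lesssim d^{-1}.
\end{equation}
The map $(a_B)\mapsto([a_A,e_A\wedge e_B])$ has norm $O(d)$. By \eqref{J}, the last two terms of \eqref{V} are therefore uniformly bounded on $\h$. The operator $J_A\pd_A=\ad(e_j\wedge\xi)\pd_j$ preserves the homogeneous polynomials of degree $n$, and its norm on them is at most $\sqrt{d\,n(n+d-2)}\le dn$. Altogether,
\[
\|(\Delta+V)f\|_\h\lesssim\|(N^2/d+N+1)f\|_\h .
\]
On $\h_\pi$ we have $N\ge|\pi|-3$. If $n+|\lambda|$ is large and $\Real\lambda\ge-\frac12$, then both $|(n+\lambda+1)(n+\lambda+2)|$ and $|(n+\lambda)(n+\lambda+1)|$ are $\gtrsim(n+|\lambda|)^2$. So $\Delta+V$ is a relative perturbation of size $O(d^{-1}+C_0^{-1})$, and a Neumann series applies.
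\end{proof}

\subsection{The limit of large dimension}
Put
\[
\alpha=\lim_{d\to\infty}\alpha_d=2+\tfrac2{\sqrt3},\qquad\kappa=\lim_{d\to\infty}\frac{2d}{\beta_d}=\frac{16}{\alpha^2}=12-6\sqrt3,\qquad\gamma=\kappa\alpha=12-4\sqrt3 .
\]
With $z=\zeta^2$ and $Q=t^2+z$, the limits of $1-r^2\phi$ and $d\cdot P$ are
\[
w=1-\frac{\alpha z}Q,\qquad W=\frac{\kappa(1-w^2)}{2z}=\frac\gamma Q-\frac{8z}{Q^2}.
\]
Let $H=\pd_t^2-\kappa\pd_z$. The four limit equations are
\begin{align*}
&\text{(I)}\quad Hu=0,\qquad\qquad\text{(II)}\quad Hu=Wu,\qquad\qquad\text{(III)}\quad Hu=3Wu,\\
&\text{(IV)}\quad Hf=2Wf-2w_tg,\qquad Hg=Wg+\kappa z^{-1}w_tf .
\end{align*}
Let $\Z_\mu$ be the space of finite sums $|t|^{-\mu}\sum_j(\log|t|)^ju_j(z/t^2)$, $t<0$, in which each $u_j(y)$ is holomorphic near $y=0$. We denote by $n_{\rm I}(\mu),\dots,n_{\rm IV}(\mu)$ the dimensions of the spaces of solutions in $\Z_\mu$, or in $\Z_\mu\times\Z_{\mu+1}$ in the case of (IV). For a solution, the $u_j$ extend to $|y|<1$, because they satisfy linear differential equations whose only finite singular points are $0$ and $-1$.

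Under the stabilizer $SO(d-1)$ of $\omega$, the space $\mathbb F$ splits into the ten irreducible summands below. The table gives their diagrams $\sigma$, the number $i$ of factors $\omega$ they contain (the index $r$ counts as one), and the equation they will lead to.
\[
\begin{array}{l|c|c|c}
\text{summand}&\sigma&i&\text{equation}\\\hline
a_0\in\Lambda^2T&(1,1)&0&\rm I\\
a_r\in\Lambda^2T&(1,1)&1&\rm I\\
a_A\in\Lambda^2T,\ \text{trace-free}&(1,1,1),\ (2,1)&0&\rm I\\
a_r\in\omega\wedge T&(1)&2&\rm II\\
a_A\in\omega\wedge T,\ \text{trace-free}&(1,1),\ (2)&1&\rm II\\
a_A\in\C\,\omega\wedge e_A,\ \text{pure trace}&\emptyset&1&\rm III\\
a_A=Y\wedge e_A,\ Y\in T&(1)&0&{\rm IV},\ f\\
a_0=\omega\wedge Y,\ Y\in T&(1)&1&{\rm IV},\ g
\end{array}
\]
In the scalar case there are two summands: $\Lambda^2T$, with $\sigma=(1,1)$, $i=0$ and equation (I), and $\omega\wedge T$, with $\sigma=(1)$, $i=1$ and equation (II).

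The elements of $\h_\pi$ are power series in $\zeta$ with values in $M=\operatorname{Hom}_{SO(d)}(V_\pi,L^2(\Sp^{d-1},\mathbb F))$. By Frobenius reciprocity and the branching rule \cite[Chapter 8]{GoW}, for large $d$ the space $M$ has an orthonormal basis with one vector for each summand such that $\pi_1\ge\sigma_1\ge\pi_2\ge\sigma_2\ge\cdots$. We say that these summands \emph{occur} in $\pi$, and we use this basis to identify the spaces $M$ for different $d$. To a summand that occurs we attach the integer
\[
\ell=|\pi|-|\sigma|+i\ \ge i .
\]

\begin{prop}\label{limit}
Fix $\pi$. For large $d$ the spaces $\h_\pi$ can be identified, by unitary maps of $M$ that tend to the identity, in such a way that $\T_d(\lambda)(N+1)^{-2}$ converges in norm, locally uniformly in $\lambda$. The limit $\T_\infty(\lambda)(N+1)^{-2}$ is the identity plus a compact operator.

The pencil $\T_\infty$ is a direct sum of blocks, one for each summand that occurs, except that the last two summands form a single block. The multiplicity of $\lambda$ for a block is $n_X(\lambda+1+\ell)$, where $X$ is the equation in the table and, for {\rm(IV)}, $\ell=|\pi|-1$. The same holds for $\T_d^{\rm sc}$, with multiplicities $n_X(\lambda+\ell)$.
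\end{prop}
\begin{proof}
All operator bounds in this proof refer to $M$. Let $\nabla$ be the Levi-Civita connection of the sphere, acting on the tensor bundles in the table. Let $\tilde J_A$ be the action of $e_A\wedge\omega$ on the form index, and let $\tilde\Pi$ be the projection onto $a_r$. Then $\pd_A=\nabla_A+J_A+\tilde J_A$, and $J$, $\tilde J$ are parallel. On a homogeneous bundle over the sphere, $\nabla^*\nabla$ is the difference of the Casimir operators of $SO(d)$ and $SO(d-1)$. Thus
\[
\nabla^*\nabla=\sum_j\pi_j(\pi_j+d-2j)-\sum_j\sigma_j(\sigma_j+d-1-2j)=d(|\pi|-|\sigma|)+O(1).
\]

Next we bound the mixed terms. Write $J_A=C_A-C_A^*$ with $C_A=J_A\Pi$. By \eqref{J}, $C_AC_A^*\le2$, and so $|C_Au_A|^2\le2\sum_A|u_A|^2$. Hence $C_A\nabla_A=O(\sqrt d)$. Its adjoint $-C_A^*\nabla_A$ obeys the same bound, so $J_A\nabla_A=O(\sqrt d)$. In the same way $\tilde J_A=\tilde C_A-\tilde C_A^*$, where $\tilde C_A\tilde C_A^*\le1$ and $\tilde C_A^*\tilde C_A=(d-1)\tilde\Pi$. This gives $\tilde J_A\nabla_A=O(\sqrt d)$. It also gives $\tilde J_AJ_A=\tilde C_AJ_A+(\tilde C_AJ_A)^*=O(\sqrt d)$. For the spherical Laplacian of the Cartesian components, and for the first term in \eqref{V}, we conclude that
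\begin{equation}\label{ang}
-d^{-1}\Delta_{\Sp^{d-1}}=|\pi|-|\sigma|+\Pi+\tilde\Pi+O(d^{-1/2})=\ell+O(d^{-1/2}),\qquad-d^{-1}J_A\pd_A=\Pi+O(d^{-1/2}).
\end{equation}

Let $\hat\ell$ be the operator on $M$ that multiplies spherical harmonics by their degree. It is bounded by $|\pi|+3$, so \eqref{ang} gives $\hat\ell=\ell+O(d^{-1/2})$. Both operators are self-adjoint with integer spectrum. They are therefore conjugate by a unitary map $1+O(d^{-1/2})$. After this conjugation, $\h_\pi$ consists of the $M$-valued Hardy functions on $|\zeta|<\frac12$ whose components have the form $\zeta^\ell u(z)$. This space does not depend on $d$.

By \eqref{lap}, $\Delta$ acts on $u$ as $\kappa\pd_z$, up to an error that is $o(1)$ relative to $(N+1)^2$. The operator $V$ is multiplication by a matrix function of $\zeta$, and it suffices to find its uniform limit on $|\zeta|=\frac12$. By \eqref{J} and \eqref{ang}, the first two terms of \eqref{V} equal $d(2\phi-r^2\phi^2)\Pi+o(1)$, which tends to $W\Pi$.

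It remains to treat \eqref{calF}. By \eqref{J} and \eqref{sizes}, the terms containing $P+r^2R$ are $O(d^{-1/2})$. The map $(a_B)\mapsto([a_A,e_A\wedge e_B])$ has the eigenvalue $d-2$ on $\omega\wedge e_A$, the eigenvalue $d-3$ on $Y\wedge e_A$, and the eigenvalues $2,-1,1,-1$ on the four trace-free summands. So it contributes $2W$ on the two trace summands and nothing on the others. In the terms containing $r\phi_t=O(d^{-1/2})$, the coupling with $a_0\in\Lambda^2T$ tends to zero by \eqref{J}. The remaining coupling acts on fields
\begin{equation}\label{fg}
a_A=\zeta^{|\pi|-1}f\;Y\wedge e_A,\qquad a_0=\zeta^{|\pi|-1}g\;r\,\omega\wedge Y
\end{equation}
by $(f,g)\mapsto(2r^2\phi_tg,\,-2(d-2)\phi_tf)$, and this tends to $(-2w_tg,\,\kappa z^{-1}w_tf)$. The coordinates $(f,g)$ are admissible in the limit, since the norms of $\sqrt{\beta_d}\,\omega\wedge Y$ and $(Y\wedge e_A)_A$ have the ratio $\sqrt{\beta_d/(d-2)}\to\sqrt{2/\kappa}$.

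We have obtained the equations in the table. Finally, $\zeta^\ell u$ is homogeneous of degree $-\lambda-1$ in $(t,\zeta)$ exactly when $u$ has degree $-(\lambda+1+\ell)$. The scalar case is the same without $\tilde J$ and $\mathcal F$.
\end{proof}

The following facts about the limit equations are proved in Appendix \ref{app}.

\begin{prop}\label{limspec}
\begin{enumerate}
\item[(i)] $n_{\rm I}(\mu)=0$ for $\Real\mu>0$, and $n_{\rm I}(0)\ge1$.
\item[(ii)] $n_{\rm II}(\mu)=0$ for $\Real\mu\ge2$.
\item[(iii)] $n_{\rm III}(3)=1$, and $n_{\rm III}(\mu)=0$ for all other $\mu$ with $\Real\mu\ge2$.
\item[(iv)] $n_{\rm IV}(2)=1$, and $n_{\rm IV}(\mu)\le n_{\rm II}(\mu)$ for all other $\mu$ with $\Real\mu\ge1$. For $\mu=2$ the solutions are the multiples of
\[
f_*=\frac{1-w^2}z=\frac{2\alpha}Q-\frac{\alpha^2z}{Q^2},\qquad g_*=\frac{w_t}z=\frac{2\alpha t}{Q^2}.
\]
\end{enumerate}
\end{prop}

To return to finite $d$ we use the operator version of Rouch\'e's theorem \cite{GS}. Suppose that a holomorphic Fredholm family is invertible on the boundary of a bounded domain. Then every holomorphic family that is uniformly close enough to it has the same total multiplicity in the domain, and has a meromorphic inverse there.

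The proof of Lemma \ref{apriori} also covers the limit pencils, so each of them has finitely many eigenvalues in $\Real\lambda\ge-\frac12$. Choose $\eta\in(0,\frac12)$ such that, for $|\pi|<C_0$, none of these lies in $-\eta\le\Real\lambda<0$. Let $m(\pi)$ and $m^{\rm sc}(\pi)$ be the total multiplicities of $\T_d$ and $\T_d^{\rm sc}$ on $\h_\pi$ in $\Real\lambda>-\eta$.

\begin{lem}\label{count}
The number $n_0=\sum_{\Real\mu\ge1}n_{\rm II}(\mu)$ is finite. For large $d$,
\begin{gather*}
m(\emptyset)=1,\qquad m((1))\le2+n_0,\qquad m((1,1))=m((2))=1,\\
m^{\rm sc}((1))=n_0,\qquad m^{\rm sc}((1,1))\ge1,
\end{gather*}
and $m(\pi)=0$ for all other $\pi$. The eigenvalue $\lambda_d$ counted by $m((2))$ tends to zero as $d\to\infty$.
\end{lem}
\begin{proof}
By Lemma \ref{apriori}, Proposition \ref{limit} and Rouch\'e's theorem, it suffices to count the eigenvalues of the limit pencils in $\Real\lambda\ge0$. We apply Proposition \ref{limspec}.

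Blocks (I) of $\T_\infty$ have $\Real\mu\ge1$ and blocks (II) have $\Real\mu\ge2$, so they contribute nothing. A block (III) has $\mu=\lambda+2+|\pi|$. It contributes $\lambda=1$ for $\pi=\emptyset$ and $\lambda=0$ for $\pi=(1)$. A block (IV) requires $|\pi|\ge1$ and has $\mu=\lambda+|\pi|$. It contributes at most $1+n_0$ eigenvalues for $\pi=(1)$, the simple eigenvalue $0$ for $|\pi|=2$, and nothing for $|\pi|\ge3$.

For $\pi=(1)$ the scalar limit pencil is a single block (II) with $\mu=\lambda+1$. For $\pi=(1,1)$ it contains a block (I) with $\mu=\lambda$.
\end{proof}

\subsection{The quadrupole eigenvalue}\label{secquad}
No symmetry accounts for $\lambda_d$, so we have to determine on which side of the imaginary axis it lies.

\begin{prop}\label{quad}
There is $c_*>0$ such that $d\cdot\lambda_d\to-c_*$ as $d\to\infty$.
\end{prop}
\begin{proof}
\emph{Step 1: An approximate eigenfunction.} Let $S$ be a trace-free symmetric matrix with Hilbert--Schmidt norm one. Put $X=Sx$ and $Z_l=x\wedge((x\cdot X)e_l-x_lX)$. The one-form $b=\iota_XF$ has type $(2)$ and is homogeneous of degree $-1$. By \eqref{F},
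\[
b_l=P\,X\wedge e_l+RZ_l,\qquad b_0=-\phi_t\,x\wedge X .
\]
For each $k$, the one-form $F_{k\nu}$ solves the linearized equation and has zero covariant divergence, so it is annihilated by $\Pc$. Hence $(\Pc b)_\nu=2S^{jk}D_jF_{k\nu}$. From \eqref{F} we get
\begin{align*}
S^{jk}\pd_jF_{kl}&=(P'+R)\,X\wedge e_l-R\,x\wedge Se_l+R'Z_l,\\
S^{jk}[A_{*j},F_{kl}]&=-\phi(P+r^2R)\,X\wedge e_l-\phi P\,x\wedge Se_l+\phi RZ_l .
\end{align*}
Since $P'=2(1-r^2\phi)R-2\phi P$, it follows that
\begin{equation}\label{Pb}
(\Pc b)_l=3P'\,X\wedge e_l-2(R+\phi P)\,x\wedge Se_l+2(R'+\phi R)Z_l,\qquad(\Pc b)_0=-2\phi_t'\,x\wedge X .
\end{equation}

The spherical means of $|S\omega|^2$ and $(\omega\cdot S\omega)^2$ are $1/d$ and $2/(d(d+2))$. Thus, for $|\zeta|=\frac34$, the $L^2(\Sp^{d-1})$ norms of $(X\wedge e_l)_l$, $(x\wedge Se_l)_l$ and $x\wedge X$ are $O(\sqrt d)$, and that of $(Z_l)_l$ is $O(d)$. The part of $(X\wedge e_l)_l$ in the summand $Y\wedge e_A$ has norm $\simeq\sqrt d$, and the rest has norm $O(1)$. The forms $x\wedge Se_l$ and $Z_l$ have no part in that summand. Moreover, $R$, $P'$ and $\phi_t'$ are $O(d^{-2})$, and $R'=O(d^{-3})$.

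Let $v_d\in\h_{(2)}$ be the profile of $\beta_db$, written in the coordinates \eqref{fg} with $Y$ the tangential part of $\sqrt{\beta_d}\,S\omega$. We have $\beta_dP\to f_*$, $-\beta_d\phi_t\to g_*$ and $'=2\beta_d^{-1}\pd_z$. The bounds above show that $v_d$ converges, in the domain of $N^2$, to the vector $v=(f_*,g_*)$ in the block (IV). By \eqref{Pb} they also show that
\begin{equation}\label{resid}
\T_d(0)v_d=-\beta_d^{-1}s_d,
\end{equation}
where $s_d$ is bounded and its part in the block (IV) tends to $s=(6\pd_zf_*,4\pd_zg_*)$.

\emph{Step 2: The adjoint eigenvector.} We represent homogeneous functions of $(t,z)$ by their values at $z=1$. These are power series in $1/t$, even for $f$ and odd for $g$. Put $c=\kappa/4$ and define a linear functional on even series by
\[
\I(t^{-2n})=\frac{c^n}{(\frac12)_n},\qquad(x)_n=x(x+1)\cdots(x+n-1).
\]
Because of the factorial denominator, $\I$ is bounded on the Hardy space of any disc about $1/t=0$. Checking monomials gives
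\begin{equation}\label{ibp}
\I(\psi_t+2ct\psi)=0\qquad\text{for every odd series }\psi .
\end{equation}
On functions of a fixed homogeneity, $H$ acts as $\pd_t^2+2ct\pd_t$ plus a constant. By \eqref{ibp}, the block (IV) of $\T_\infty(0)$ is therefore symmetric for the bilinear form
\[
\langle(f,g),(\tilde f,\tilde g)\rangle=\I(\kappa f\tilde f-2g\tilde g).
\]
Hence $v^*=\langle v,\cdot\,\rangle$, extended by zero to the other blocks, annihilates the range of $\T_\infty(0)$. In this representation $\T_\infty(\lambda)=|t|^\lambda\T_\infty(0)|t|^{-\lambda}$, so $\pd_\lambda\T_\infty(0)=-2t^{-1}\pd_t+t^{-2}$. Applying \eqref{ibp} to $t^{-1}f_*^2$ and $t^{-1}g_*^2$, we obtain
\begin{equation}\label{denom}
v^*(\pd_\lambda\T_\infty(0)v)=\tfrac\kappa2\langle v,v\rangle .
\end{equation}

\emph{Step 3: Two signs.} Let $q=(1+t^2)^{-1}$ and $I_n=\I(q^n)$. The binomial series and Kummer's transformation give
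\[
I_n=\frac{c^n}{(\frac12)_n}\,{}_1F_1(n;n+\tfrac12;-c)=\frac{e^{-c}c^n}{(\frac12)_n}\,{}_1F_1(\tfrac12;n+\tfrac12;c).
\]
The last factor is positive and decreases with $n$, so $0<I_{n+1}\le cI_n/(n+\frac12)$. As $c<0.41$, we get $I_3<0.17\,I_2$ and $I_4<0.12\,I_3$. At $z=1$,
\[
f_*=\alpha q(2-\alpha q),\quad\pd_zf_*=-\alpha q^2(2+\alpha-2\alpha q),\quad g_*^2=4\alpha^2(q^3-q^4),\quad\pd_zg_*=-2qg_* .
\]
Using $\kappa\alpha^2=16$ and $3.15<\alpha<3.16$, we find
\begin{align*}
\langle v,v\rangle&=64I_2-(64\alpha+8\alpha^2)I_3+24\alpha^2I_4>(64-283\cdot0.17)\,I_2>0,\\
\langle v,s\rangle&=-192(2+\alpha)I_3+(576\alpha+160\alpha^2)I_4-256\alpha^2I_5<(-988+3420\cdot0.12)\,I_3<0 .
\end{align*}

\emph{Step 4: Conclusion.} The operator $\T_d(\lambda_d)$ has index zero and a nontrivial kernel, so some functional $v_d^*\ne0$ annihilates its range. The range of $\T_\infty(0)$ is closed and has codimension one, and $v^*\neq0$ by Step 3. By Proposition \ref{limit}, we can therefore normalize $v_d^*$ so that $v_d^*\to v^*$ in norm. Now \eqref{resid} and \eqref{denom} give
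\[
0=v_d^*(\T_d(\lambda_d)v_d)=-\beta_d^{-1}\big(\langle v,s\rangle+o(1)\big)+\lambda_d\big(\tfrac\kappa2\langle v,v\rangle+o(1)\big).
\]
Since $d/\beta_d\to\kappa/2$, the claim follows with $c_*=-\langle v,s\rangle/\langle v,v\rangle$.
\end{proof}

\subsection{Spectrum of the generator}\label{secspec}
\begin{proof}[Proof of Theorem \ref{modes}]
By Proposition \ref{split}, the modes with $\Real\lambda\ge0$ span a finite-dimensional representation of $SO(d)$. We may therefore treat each type separately. Lemma \ref{count} and Proposition \ref{quad} leave only the types $\emptyset$, $(1)$ and $(1,1)$. For these we construct enough trivial modes to attain the bounds of Lemma \ref{count}.

If $K$ is a translation, then $\iota_KF$ is a mode of rate $1$. Now let $K$ be a boost. Then $D^\nu(\iota_KF)_\nu=t^{-2}h(\xi)$, where $h$ has type $(1)$ and belongs to the scalar version of $\h$. The function
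\[
\chi_K=\operatorname*{Res}_{\lambda=0}\ \lambda^{-1}|t|^{-\lambda}\big(\T_d^{\rm sc}(\lambda)^{-1}h\big)(\xi)
\]
is a polynomial in $\tau$ with smooth coefficients, and $D^\mu D_\mu\chi_K=-t^{-2}h$. So $\iota_KF+D\chi_K$ solves the linearized equation and has zero covariant divergence. It is thus a mode of rate $0$. Finally, each scalar mode $\chi$ with $\Real\lambda>-\eta$ gives the mode $D\chi$.

By \eqref{indep}, these modes are linearly independent. The time translation supplies one copy of $V_\emptyset$. The space translations, the boosts and the scalar modes supply $2+n_0$ copies of $V_{(1)}$. The scalar modes also supply a copy of $V_{(1,1)}$. By Lemma \ref{count}, they span all modes of these three types with $\Real\lambda>-\eta$.
\end{proof}

\section{Nonlinear stability}\label{nonlin}
Fix $d$ so large that Theorem \ref{modes} holds, and fix $k>\frac d2+2$ as in Proposition \ref{split}. From now on all functions are real.

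\subsection{Stabilizing the nonlinear evolution}
The first component of $\mb N(\mb f)$ is zero. The second is a sum of quadratic and cubic terms in $f_1$, $\nabla f_1$ and $f_2$, with smooth coefficients. Since $H^{k-1}(\B^d)$ is an algebra, we have $\mb N(0)=0$ and
\begin{equation}\label{Nlip}
\|\mb N(\mb f)-\mb N(\mb g)\|_{\Hil^k}\lesssim(\|\mb f\|_{\Hil^k}+\|\mb g\|_{\Hil^k})\|\mb f-\mb g\|_{\Hil^k}
\end{equation}
on the unit ball of $\Hil^k$.

\begin{prop}\label{stable}
There is a Lipschitz map $\mb h$ from a neighborhood of $0$ in $\ker\mb P$ to $\rg\mb P$, with $\|\mb h(\mb f)\|_{\Hil^k}\lesssim\|\mb f\|_{\Hil^k}^2$, such that the solution of Eq.~\eqref{evol} with data $\mb f+\mb h(\mb f)$ is global and satisfies
\[
\|\mb u(\tau)\|_{\Hil^k}\lesssim e^{-\eps_*\tau}\|\mb f\|_{\Hil^k}.
\]
If the data are smooth, so is the solution.
\end{prop}
\begin{proof}
On $\rg\mb P$ the semigroup extends to a group, which grows at most polynomially as $\tau\to-\infty$. Consider the map
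\[
\mb u\mapsto\mb S(\tau)\mb f+\int_0^\tau\mb S(\tau-\tau')(\mb I-\mb P)\mb N(\mb u(\tau'))\,d\tau'-\int_\tau^\infty\mb S(\tau-\tau')\mb P\mb N(\mb u(\tau'))\,d\tau'
\]
in the norm $\sup_{\tau\ge0}e^{\eps_*\tau}\|\mb u(\tau)\|_{\Hil^k}$. By Proposition \ref{split} and \eqref{Nlip}, on a ball of small radius $\rho$ the integral terms have size $O(\rho^2)$ and Lipschitz constant $O(\rho)$. For small $\mb f$ there is thus a fixed point of size $O(\|\mb f\|_{\Hil^k})$, and it depends Lipschitz continuously on $\mb f$. It is a mild solution of Eq.~\eqref{evol} with $(\mb I-\mb P)\mb u(0)=\mb f$, and we set $\mb h(\mb f)=\mb P\mb u(0)$. Higher regularity persists by the tame product estimates and Gronwall's inequality.
\end{proof}

\subsection{Evolution near the blowup solution}
Let $(\bar A,\bar E)$ be as in Theorem \ref{main}. Solve Eq.~\eqref{red} with the data
\[
a_j=\bar A_j-A_{*j},\qquad\pd_ta_j=\bar E_j-\pd_tA_{*j},\qquad a_0=0,\qquad\pd_ta_0=D^ja_j
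\]
at $t=-2$. The coefficients are smooth on the compact set $\Omega=\{-2\le t\le-\frac14,\ |x|\le1-t\}$. For small $\delta$, the local theory of semilinear wave equations gives a smooth solution $A^{\rm loc}=A_*+a$ on $\Omega$. By Section \ref{gauge} it solves Eq.~\eqref{YM}. The energy inequality bounds all spacetime derivatives of $a$ of order at most $k$ by $O(\delta)$ in $L^2(\Lambda\Sigma)$. Here $\Sigma=\{-1\}\times\overline{\B^d}$, and the bound is uniform for Poincar\'e transformations $\Lambda$ near the identity.

For $\mb p\in\rg\mb P$ let $a_{\mb p}$ be the solution of $\Pc a=0$ with data $\mb p$. By Theorem \ref{modes},
\[
a_{\mb p}=\mathcal L_{K_{\mb p}}A_*+D\chi_{\mb p}.
\]
After choosing a basis and taking real parts, we may assume that $K_{\mb p}$ and $\chi_{\mb p}$ are real and linear in $\mb p$. Since $a_{\mb p}$ solves both $\Pc a=0$ and the linearization of \eqref{YM}, its covariant divergence is parallel. By \eqref{indep}, this divergence is zero.

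Put $\Lambda_{\mb p}=\exp K_{\mb p}$ and $A_{\mb p}=(\Lambda_{\mb p}^*A^{\rm loc})^{\exp\chi_{\mb p}}$. For small $\mb p$, this is a Yang--Mills field on $\mathcal C\cap\{-1\le t\le-\frac12\}$. Take the Cauchy data of $a=A_{\mb p}-A_*$ on $\Sigma$, replace $\pd_ta_0$ by $D^ja_j$, and call the result $\mb U(\mb p)$. The replacement enforces $G=0$ on $\Sigma$. It changes neither $A_j$ nor $F[A]_{0j}$ there, so the Gauss law still holds.

\begin{lem}\label{shoot}
If $\delta$ is small, there is $\mb p\in\rg\mb P$ with $\|\mb p\|_{\Hil^k}+\|\mb U(\mb p)\|_{\Hil^k}\lesssim\delta$ and
\[
\mb P\mb U(\mb p)=\mb h\big((\mb I-\mb P)\mb U(\mb p)\big).
\]
\end{lem}
\begin{proof}
The map $\mb U$ is continuous into $\Hil^k$ because $A^{\rm loc}$ is smooth. By Taylor's theorem,
\[
(\Lambda_{\mb p}^*A_*)^{\exp\chi_{\mb p}}-A_*=a_{\mb p}+O(\|\mb p\|^2)
\]
in $C^k$ near $\Sigma$. The replacement of $\pd_ta_0$ is a bounded linear map on $\Hil^k$, and it fixes the data of $a_{\mb p}$. Together with the bound on $A^{\rm loc}-A_*$, this gives
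\[
\|\mb U(\mb p)-\mb p\|_{\Hil^k}\lesssim\delta+\|\mb p\|^2_{\Hil^k}.
\]
Hence, if $C_1$ is large and $\delta$ is small, the continuous map $\mb p\mapsto\mb p-\mb P\mb U(\mb p)+\mb h((\mb I-\mb P)\mb U(\mb p))$ sends the closed ball of radius $C_1\delta$ in $\rg\mb P$ into itself. Brouwer's theorem provides a fixed point.
\end{proof}

\subsection{Proof of the main result}
\begin{proof}[Proof of Theorem \ref{main}]
Take $\mb p$ from Lemma \ref{shoot} and set $\Lambda=\Lambda_{\mb p}$. By Proposition \ref{stable}, the smooth data $\mb U(\mb p)$ launch a smooth solution $a$ of Eq.~\eqref{red} on $\mathcal C\cap\{t\ge-1\}$, and this solution satisfies \eqref{decay}. By Section \ref{gauge}, $A_*+a$ solves Eq.~\eqref{YM}.

Smooth solutions of Eq.~\eqref{YM} in the gauge $A_0=0$ are determined by their data in the domain of dependence, since $A$ and $F[A]$ then satisfy a symmetric hyperbolic system. Any smooth connection on a truncated backward cone can be put in this gauge by parallel transport in the $t$ direction from the base. Now $A_*+a$ and $A_{\mb p}$ induce the same data on $\Sigma$. They are therefore gauge equivalent on $\mathcal C\cap\{-1\le t\le-\frac12\}$.

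Consequently, $A^{\rm loc}$ and $(\Lambda^{-1})^*(A_*+a)$ patch together to a smooth Yang--Mills connection on a bundle over $\Lambda(\mathcal C)\cap\{t\ge-2\}$. Trivializing this bundle by parallel transport from $t=-2$ yields the unique solution $A$ with $A_0=0$ and data $(\bar A,\bar E)$. By construction, $(\Lambda^*A)^g=A_*+a$ on $\mathcal C\cap\{t\ge-1\}$ for some smooth $g$.
\end{proof}

\appendix
\section{The limit equations}\label{app}
\subsection{A recurrence estimate}
We use the bounds $\kappa<1.61$, $5<\gamma<5.08$ and $3\gamma-8<7.22$.

\begin{lem}\label{rec}
The equation $Hu=(et^{-2}+aQ^{-1}-bzQ^{-2})u$ has no nonzero solution in $\Z_\nu$ in the following cases:
\begin{enumerate}
\item[(A)] $(e,a,b)=(0,\gamma,8)$ and $\Real\nu\ge2$;
\item[(B)] $(e,a,b)=(2,3\gamma-8,8)$ and $\Real\nu\ge3$;
\item[(C)] $(e,a,b)=(2,2\gamma-8,0)$ and $\Real\nu\ge3$.
\end{enumerate}
\end{lem}
\begin{proof}
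The coefficient of the highest power of $\log|t|$ is itself a solution. So suppose that $u=|t|^{-\nu}\sum_nc_n(z/t^2)^n$ is a nonzero solution. With $\delta_n=(\nu+2n)(\nu+2n+1)-e-a$, the equation reads
\begin{equation}\label{recur}
\delta_nc_n=\kappa(n+1)c_{n+1}+\sum_{j=1}^n(-1)^j(a+bj)c_{n-j}.
\end{equation}
The radius of convergence is at least one, so $(\frac23)^n|c_n|$ attains its maximum. At an index $n$ where it does, \eqref{recur} gives
\[
|\delta_n|\le\rho_n:=\tfrac32\kappa(n+1)+\sum_{j=1}^n(a+8j)(\tfrac23)^j .
\]
We claim that this fails for every $n\ge1$. For $n=1$ we have $|\delta_1|>14.9$ and $\rho_1<13.6$ in case (A), and $|\delta_1|>20$ and $\rho_1<15$ in cases (B) and (C). In all three cases,
\[
|\delta_n|>(2n+2)(2n+3)-5.08 .
\]
Thus $|\delta_2|>36$ and $|\delta_3|>66$, while $\rho_2<28$ and $\rho_3<40$. For $n\ge4$, summing the whole series gives $\rho_n<2.42(n+1)+63<|\delta_n|$. This proves the claim.

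The maximum is therefore attained at $n=0$. Normalize $c_0=1$. Then $|c_n|\le(\frac32)^n$ and $|\delta_0|\le\rho_0<2.42$. In cases (B) and (C) this contradicts $|\delta_0|>12-9.22$.

In case (A) put $s=\nu+\frac12$, so that $\Real s\ge\frac52$ and $\delta_0=s^2-\gamma-\frac14$. From $|\Imag\delta_0|<2.42$ we get $|\Imag s|<\frac12$, and hence $\Real\delta_0>0$. The number $\delta_1=\delta_0+4s+4$ then satisfies $\Real\delta_1>14$ and $|\Imag\delta_1|<5$. It follows that $|\arg(\delta_0\delta_1)|<\frac{3\pi}4$. On the other hand, \eqref{recur} for $n=0$ and $n=1$ gives
\[
\delta_0\delta_1=\kappa(2\kappa c_2-\gamma-8),\qquad|2\kappa c_2|<7.3<(\gamma+8)/\sqrt2 .
\]
So $\delta_0\delta_1$ makes an angle of less than $\frac\pi4$ with the negative real axis, which is a contradiction.
\end{proof}

\subsection{Removing the symmetry modes}
We use the Darboux transformation. If $Hu=Uu$ and $Hu_0=Uu_0$, then $\tilde u=u_0\,\pd_t(u/u_0)$ satisfies
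\begin{equation}\label{darboux}
H\tilde u=(U-2\pd_t^2\log u_0)\tilde u .
\end{equation}
This follows by differentiating the equation $Hp+2(\pd_t\log u_0)p_t=0$ for $p=u/u_0$. Direct computation, using $\gamma\alpha=16$ and $\gamma=24-6\alpha$, gives
\begin{equation}\label{ids}
Hw=Ww,\qquad W_t=-\frac{\kappa ww_t}z,\qquad-2\pd_t^2\log w_t=\frac2{t^2}-\frac8Q+\frac{16z}{Q^2}.
\end{equation}
The first two identities show that $g_*$ solves (III) and that $(f_*,g_*)$ solves (IV). Finally, expanding in powers of $z$ shows that
\begin{equation}\label{static}
p\in\Z_\nu\setminus\{0\}\text{ and }p_t=0\quad\text{imply}\quad\nu=-2n\text{ and }p\in\C z^n\text{ for some integer }n\ge0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{limspec}]
(i) The recurrence for (I) is $(\mu+2n)(\mu+2n+1)c_n=\kappa(n+1)c_{n+1}$. For $\Real\mu>0$ its nonzero solutions have radius of convergence zero. For $\mu=0$ the constants are solutions.

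(ii) This is case (A) of Lemma \ref{rec}.

(iii) Let $u\in\Z_\mu$ solve (III), with $\Real\mu\ge2$. Apply \eqref{darboux} with $u_0=g_*\in\Z_3$, whose profile does not vanish at $z=0$. By \eqref{ids}, the function $\tilde u\in\Z_{\mu+1}$ solves the equation of case (B). Hence $\tilde u=0$. By \eqref{static}, applied to $u/g_*\in\Z_{\mu-3}$, either $u=0$, or $\mu=3$ and $u\in\C g_*$.

(iv) Let $(f,g)\in\Z_\mu\times\Z_{\mu+1}$ solve (IV), with $\Real\mu\ge1$. Since $w=1$ at $z=0$, we may define
\[
h=f/w\in\Z_\mu,\qquad\psi=g+h_t\in\Z_{\mu+1},\qquad l=w_t/w .
\]
The first equation of (IV) and $Hw=Ww$ give
\begin{equation}\label{heq}
Hh=Wh-2l\psi .
\end{equation}
Differentiate this in $t$ and add the second equation of (IV). By \eqref{ids} the terms $W_th$ and $\kappa z^{-1}w_tf$ cancel, and we are left with $H\psi=W\psi-2(l\psi)_t$. Therefore $u=w\psi$ satisfies
\[
Hu=(2W-2\pd_t^2\log w)u .
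\]
The pair $(f_*,g_*)$ yields the solution $u_0=-w_t/(zw)\in\Z_3$, whose profile does not vanish at $z=0$. In \eqref{darboux} the terms containing $\log w$ cancel. So $\tilde u\in\Z_{\mu+2}$ solves the equation with potential
\[
2W-2\pd_t^2\log w_t=\frac2{t^2}+\frac{2\gamma-8}Q .
\]
Case (C) of Lemma \ref{rec} gives $\tilde u=0$. By \eqref{static}, applied to $u/u_0\in\Z_{\mu-2}$, either $u=0$, or $\mu=2$ and $u\in\C u_0$. In the latter case we subtract a multiple of $(f_*,g_*)$ to arrange $u=0$.

Once $u=0$, we have $(f,g)=(wh,-h_t)$, and $h$ solves (II) by \eqref{heq}. This proves $n_{\rm IV}(\mu)\le n_{\rm II}(\mu)$ for $\mu\ne2$. For $\mu=2$ it gives $1\le n_{\rm IV}(2)\le1+n_{\rm II}(2)=1$.
\end{proof}

\end{document}
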